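\documentclass[12pt]{amsart}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\swapnumbers

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title[Homotopies of high distance Heegaard surfaces]{Null-homotopic loops and homotopy motions of high distance Heegaard surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 57K30}
\keywords{Heegaard splitting, mapping class group, curve complex, small cancellation}

\begin{abstract}
We show that when the distance of a Heegaard splitting exceeds a universal constant, the mapping classes realized by homotopies of the Heegaard surface form the free product of two groups, one from each handlebody. The essential simple loops in the surface that are null-homotopic in the 3-manifold are exactly the images of the meridians under this group. This answers a question of Minsky.
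\end{abstract}

\maketitle

A \textit{Heegaard surface} in a closed, connected, orientable 3-manifold $M$ is a surface $\Sigma$ that cuts $M$ into two handlebodies $H^+$, $H^-$. We assume throughout that its genus $g$ is at least two. A \textit{meridian} of $H^\pm$ is an essential simple loop in $\Sigma$ that bounds a disk in $H^\pm$. The meridians form two subsets $\Delta^\pm$ of the curve graph, and Hempel's \textit{distance} $d(\Sigma)$ is the distance between them~\cite{hempel}. Let $\Gamma(M,\Sigma)$ be the group of mapping classes $\phi$ of $\Sigma$, possibly orientation reversing, such that the inclusion $\iota : \Sigma \to M$ is homotopic to $\iota \circ \phi$. It contains the group $G^\pm$ of classes that extend to homeomorphisms of $H^\pm$ homotopic to the identity. It preserves the set $Z$ of essential simple loops in $\Sigma$ that are null-homotopic in $M$.

The mapping classes realized by isotopies of $\Sigma$, rather than homotopies, are well understood at high distance. The isotopy subgroup is trivial when $d(\Sigma) > 3$~\cite{meddist}. After one stabilization of a high distance splitting, Johnson~\cite{johnson} showed that it is generated by two subgroups, one supported in each of the original handlebodies, and he conjectured that it is their amalgamated product. Iguchi~\cite{iguchi} later proved that it is finitely presented.

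Much less has been known about homotopies, even before stabilizing. In 2005, Minsky~\cite[Question 5.4]{haifa} asked when $Z$ is the orbit of the meridians under $\langle G^+, G^- \rangle$, and singled out the case of large distance. Lee and Sakuma~\cite{leesak} settled the analogous question for two-bridge spheres. Bowditch, Ohshika and Sakuma (see~\cite{ohsak}) showed that $G^+$ and $G^-$ generate their free product once $d(\Sigma)$ exceeds a bound depending on $g$, and~\cite{ohsak} also gives partial information about $Z$ under a bounded geometry hypothesis. Koda and Sakuma~\cite{kodasak} asked when $\Gamma(M,\Sigma) = \langle G^+, G^- \rangle$, and showed that this can fail for splittings induced by open books. We answer both questions for all splittings of high distance:

\begin{Thm}
\label{mainthm}
There is a constant $D$, independent of $M$ and of the genus, such that every Heegaard surface with $d(\Sigma) \geq D$ has the following properties.
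\begin{enumerate}
\item An essential simple loop in $\Sigma$ is null-homotopic in $M$ if and only if it is the image of a meridian under an element of $\langle G^+, G^- \rangle$.
\item $\Gamma(M,\Sigma) = \langle G^+, G^- \rangle \cong G^+ * G^-$.
\end{enumerate}
\end{Thm}

Orientation reversing classes cannot be left out. A handlebody is the product of a planar surface with an interval, and the reflection $r$ of the interval gives an element of $G^+$. The proof shows that the loops of $r(\Delta^-) \subset Z$ cannot be reached from the meridians using only the orientation preserving elements of $G^+$ and $G^-$. We make no attempt to find the best value of $D$. Along the way we obtain an analogue of Magnus's Freiheitssatz:

\begin{Thm}
\label{freithm}
If $d(\Sigma) \geq D$ then every proper free factor of $\pi_1(H^+)$ or $\pi_1(H^-)$ injects into $\pi_1(M)$.
\end{Thm}

The sweep-out methods of~\cite{johnson} need embedded surfaces, so they say nothing about a singular disk. We use a curvature count in the style of small cancellation theory, as Lee and Sakuma did for two-bridge links. The obstacle in higher genus is that the relators of a Heegaard diagram share very long subwords. We show that two paths spelling such a subword must be parallel in $\Sigma$, so that these overlaps can be pushed out of a singular disk.

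Section~\ref{wordsect} collects facts about handlebodies and states the key Lemma. In Section~\ref{levelsect} we use the distance to find twenty well separated length scales in a Heegaard diagram, and in Section~\ref{parallelsect} we use them to recognize parallel paths. The curvature count and the proof of Theorem~\ref{freithm} are in Section~\ref{disksect}. The key Lemma and Theorem~\ref{mainthm} are proved in Section~\ref{proofsect}.

\section{Words in handlebodies}
\label{wordsect}

A constant is \textit{universal} if it depends on neither $M$ nor $g$. We write $d(\cdot,\cdot)$ for distance in the curve graph and $i(\cdot,\cdot)$ for geometric intersection number. The sets $\Delta^\pm$ span connected subgraphs~\cite{mccullough}, and there is a universal constant $\delta \geq 1$ with the following properties.
\begin{itemize}
\item Geodesic triangles in the curve graph are $\delta$-thin~\cite{mm1,ps}.
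\item A geodesic between two points of $\Delta^\pm$ stays within $\delta$ of $\Delta^\pm$~\cite{mm3,vokes}.
\item If loops $a$, $c$ are in minimal position, then every \textit{bicorn}, that is, every simple loop made of one arc of $a$ and one arc of $c$, lies within $\delta$ of any geodesic from $a$ to $c$~\cite{ps}.
\end{itemize}

We will produce elements of $G^+$ by a standard consequence of Johannson's theorem.

\begin{Lem}
\label{rigidlem}
Let $e$, $e'$ be simple loops in $\Sigma$ that are freely homotopic in $H^+$. If $d(e,\Delta^+) \geq 3$ then $t(e') = e$ for some $t \in G^+$.
\end{Lem}

\begin{proof}
The surface $\Sigma \setminus e$ is incompressible in $H^+$. An incompressible annulus in $H^+$ that is not boundary parallel can be boundary compressed to give a meridian disjoint from its boundary, so no such annulus misses $e$. Thus $H^+$ together with an annular neighborhood of $e$ is an acylindrical pared manifold. The complement of a simple loop is compressible exactly when the loop lies in a proper free factor~\cite{stallings}, so $\Sigma \setminus e'$ is also incompressible. By Johannson's theorem~\cite[Theorem 24.2]{johannson} (see also~\cite{canmcc}), a homotopy equivalence of pairs from such a pair to an acylindrical one is homotopic, through maps of pairs, to a homeomorphism. Apply this to a map homotopic to the identity that takes a neighborhood of $e'$ to a neighborhood of $e$.
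\end{proof}

A \textit{disk system} for $H^+$ is a union $\alpha$ of $g$ disjoint meridians that cuts $\Sigma$ into a connected planar surface $P$ with $2g$ boundary circles. After co-orienting $\alpha$, a path transverse to $\alpha$ \textit{spells} a word in a free basis of $\pi_1(H^+)$. Let $\hat\Sigma$ be the boundary of the universal cover of $H^+$. The lifts of the components of $\alpha$ to $\hat\Sigma$ are circles, which we call \textit{walls}. They cut $\hat\Sigma$ into copies of $P$, and the dual graph is the Cayley tree. An embedded union of loops is \textit{tight} with respect to $\alpha$ if each of its components meets $\alpha$ and each of its arcs in $P$ joins two different boundary circles. In this case its components spell cyclically reduced words.

The \textit{Whitehead graph} of a reduced word, linear or cyclic, has the boundary circles of $P$ as vertices. It has one edge for each pair of consecutive letters, joining the two circles that a path spelling those letters runs between. Adapting a term of Minsky~\cite{minsky}, we call a word \textit{blocking} if its Whitehead graph is connected after the removal of any one vertex. A word with a blocking subword is blocking. Whitehead's Lemma says that the cyclic word of a nontrivial element of a proper free factor is never blocking~\cite{stallings}.

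\begin{Lem}
\label{tightlem}
Suppose the reduced cyclic word of a simple loop $c$ is blocking. Then there is a disk system $\alpha'$ for $H^+$, defining the same basis as $\alpha$ up to conjugation, with respect to which $c$ is tight.
\end{Lem}

\begin{proof}
Let $R$ be a rose with $g$ petals, and $\varphi : \Sigma \to R$ the map that spells words. Homotope $\varphi$ so that it immerses $c$ and is transverse to the midpoints of the petals. Let $\alpha''$ be the preimage of these midpoints. If a component of $\alpha''$ bounds a disk in $\Sigma$, then an innermost such disk misses $c$, since $\varphi|_c$ does not backtrack. We can then remove its boundary by a homotopy fixed on $c$. So we may assume that all components of $\alpha''$ are essential. They are null-homotopic in $H^+$, so they bound disjoint disks.

Let $X$ be the graph dual to these disks. Up to homotopy, $\varphi$ factors as $\Sigma \to H^+ \to X \to R$, where the last map takes edges to petals. The map $\pi_1(H^+) \to \pi_1(X)$ is onto and its composition with $\pi_1(X) \to \pi_1(R)$ is an isomorphism, so both are isomorphisms. Let $X_c \subset X$ be the subgraph traversed by $c$. By Whitehead's Lemma it carries all of $\pi_1(X)$, so $X_c \to R$ is a composition of Stallings folds, each a homotopy equivalence.

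We claim there are no folds. (This argument is that of~\cite{heuwei}.) Before the last fold the graph would have two vertices, both of valence at least two because $c$ is immersed and covers every edge. The sets of directions at these two vertices would map to two sets of directions in $R$ with exactly one element in common. Removing this element would disconnect the Whitehead graph of $c$. Thus $X_c \to R$ is an isomorphism, and the $g$ components of $\alpha''$ that meet $c$ form the required system.
\end{proof}

Theorem~\ref{mainthm} will follow from the next Lemma, which says that a null-homotopic loop can always be moved much closer to a meridian. Most of the paper is spent proving it.

\begin{Lem}
\label{keylem}
There is a universal constant $C$ such that if $d(\Sigma) \geq C$ and $c \in Z \setminus \Delta^+$, then some $t \in G^+$ satisfies
$$ d(t(c), \Delta^-) \leq d(c, \Delta^+) - d(\Sigma) + C. $$
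The same holds with the signs exchanged.
\end{Lem}

\section{Waves and levels}
\label{levelsect}

Assume $d(\Sigma) \geq 3$. Choose transverse disk systems $\alpha$ for $H^+$ and $\beta$ for $H^-$ so that $n = |\alpha \cap \beta|$ is as small as possible. They are in minimal position, and they cut $\Sigma$ into polygons with at least four sides. The points of $\alpha \cap \beta$ cut each of $\alpha$ and $\beta$ into $n$ \textit{edges}.

Paths will be in general position with respect to $\alpha \cup \beta$. We write $|p|_\alpha$ and $|p|_\beta$ for the numbers of times that $p$ crosses $\alpha$ and $\beta$. An \textit{$\alpha$-line} or \textit{$\beta$-line} is a lift of a component of $\alpha$ or $\beta$ to the universal cover $\tilde\Sigma$. Two lines meet at most once. A path is \textit{taut} if its lift crosses each line at most once. A \textit{$\beta$-arc} is an embedded subarc of $\beta$, and its \textit{length} is the number of times it crosses $\alpha$. When we regard it as a path, we push it off $\beta$. We define $\alpha$-arcs in the same way.

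Let $\gamma^+$ be the minimum of $i(m,\beta)$ over meridians $m$ of $H^+$ that are disjoint from $\alpha$. Let $\gamma^-$ be the minimum of $i(m,\alpha)$ over meridians of $H^-$ disjoint from $\beta$. Both are positive. A \textit{wave} for $\alpha$ is a path in $P$, not necessarily embedded, that has both endpoints on one boundary circle and is not homotopic into that circle relative to its endpoints.

\begin{Lem}
\label{wavelem}
If $\omega$ is a wave for $\alpha$, or a closed curve in $P$ that is not null-homotopic, then $|\omega|_\beta \geq \gamma^+/2$. In particular, $\beta$ is tight with respect to $\alpha$.
\end{Lem}

\begin{proof}
First let $\omega$ be an embedded wave with its ends on a copy of the component $\alpha_1$. Joining $\omega$ to the two arcs of this circle gives meridians $m_1$, $m_2$ that can be pushed off $\alpha$, with $|m_1|_\beta + |m_2|_\beta = |\alpha_1|_\beta + 2|\omega|_\beta$. One of them, say $m_1$, separates the two copies of $\alpha_1$ in $P$, so it can replace $\alpha_1$ in the disk system. Since $n$ is minimal, $|m_1|_\beta \geq |\alpha_1|_\beta$. Therefore $\gamma^+ \leq |m_2|_\beta \leq 2|\omega|_\beta$.

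An embedded loop in $P$ that is not null-homotopic is a meridian, so it crosses $\beta$ at least $\gamma^+$ times. If $\omega$ is not embedded, it contains an embedded subloop. Either this subloop supplies $\gamma^+$ crossings, or it is null-homotopic in $P$ and we can delete it and induct.
\end{proof}

A $\beta$-arc $\sigma$ of length $A \geq 1$ cuts the components of $\alpha$ that it meets into $A$ arcs, which we call its \textit{gaps}. A \textit{gap curve} of $\sigma$ is the union of a gap with the subarc of $\sigma$ between the endpoints of that gap. It is simple, and it is essential because two lines meet at most once. Gaps and gap curves of $\alpha$-arcs are defined symmetrically.

Set $K = 1000g$. An essential simple loop $e$ is \textit{short at $A$} if $i(e,\alpha) \leq KA$ and $i(e,\beta) \leq Kn/A$. Sets of this kind appear in the proofs of hyperbolicity by Masur--Minsky~\cite{mm1} and Bowditch~\cite{bowditch}.

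\begin{Lem}
\label{shortlem}
There is a universal constant $C_0 \geq 1$ such that for each integer $1 \leq A \leq \gamma^-$, the loops that are short at $A$, together with the gap curves of all $\beta$-arcs of length $A$, form a set of diameter at most $C_0$.
\end{Lem}

\begin{proof}
Two loops that meet at most $2K$ times are a universally bounded distance apart. Indeed, Hempel's surgery~\cite[Lemma 2.1]{hempel} moves one loop a distance at most two and halves the intersection number. After eleven steps the loops meet fewer than $2g-1$ times, so they cannot fill $\Sigma$.

Two gap curves of one arc meet at most twice. Given two $\beta$-arcs of length $A$, push one off the other. Each has $A$ gaps, so each has a gap that the other crosses at most once. The two corresponding gap curves meet at most four times. Thus the gap curves form a set of universally bounded diameter.

Now let $e$ be short at $A$. There are $n$ choices of $\beta$-arc of length $A$, and each edge of $\beta$ lies in at most $A$ of them. So $e$ crosses one of these arcs at most $K$ times. It crosses one of the $A$ gaps of this arc at most $K$ times, so it meets a gap curve at most $2K$ times.
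\end{proof}

\begin{Lem}
\label{levellem}
Suppose $d(\Sigma) > 202C_0$. Then there are integers $A_1 < \dots < A_{20}$ and $B_1 > \dots > B_{20}$ with the following properties, where an essential simple loop $e$ is said to have \emph{level $j$} if $i(e,\alpha) \leq KA_j$ and $i(e,\beta) \leq KB_j$.
\begin{enumerate}
\item A loop of level $j$ and a loop of level $k \neq j$ are at distance at least three.
\item $A_{j+1} \geq 500gA_j$, \ $B_j \geq 500gB_{j+1}$ \ and \ $n/2 \leq A_jB_j \leq n$.
\item $\gamma^+ > KB_1$ and $\gamma^- > KA_{20}$.
\item Every gap curve of a $\beta$-arc with length between $A_1$ and $A_{20}$ lies within $202C_0$ of $\Delta^-$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $1 \leq A \leq \gamma^-$, choose a $\beta$-arc of length $A$ and let $s(A)$ be the gap curve of its shortest gap. Then $i(s(A),\alpha) \leq A$ and $i(s(A),\beta) \leq 2n/A$. So $s(A)$ is short at every $A'$ with $A \leq A' \leq 500gA$.

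Let $F(A) = d(s(A),\Delta^-)$. By Lemma~\ref{shortlem}, consecutive values of $F$ differ by at most $C_0$. The components of $\alpha$ are short at $1$, so $F(1) \geq d(\Sigma) - C_0$. A meridian $m^-$ that realizes $\gamma^-$ is short at $\gamma^-$, so $F(\gamma^-) \leq C_0$. Let $A_j$ be the largest $A$ with $F(A) \geq 10(21-j)C_0$, and put $B_j = \lfloor n/A_j \rfloor$. Then $F(A_j)$ is less than $10(21-j)C_0 + C_0$.

Loops that are short at two different $A_j$ are therefore at least $7C_0$ apart, which gives (1). In particular $s(A_j)$ is not short at $A_{j+1}$, which gives (2). We have $F(A) \leq 201C_0$ for all $A \geq A_1$, which gives (4). Finally, $m^-$ is not short at $A_{20}$. A meridian that realizes $\gamma^+$ is not short at $A_1$, since $d(\Sigma) > 202C_0$. This gives (3).
\end{proof}

From now on we assume $d(\Sigma) > 202C_0$ and fix these integers. Properties (1)--(3) are unchanged if we exchange $\alpha$ with $\beta$ and $A_j$ with $B_{21-j}$. Until Section~\ref{proofsect} we use only these three, so each of the following Lemmas has a \textit{mirror version} obtained by this exchange.

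\begin{Lem}
\label{denselem}
Let $j \geq 2$. A taut path $p$ with $|p|_\beta \leq B_j$ and $|p|_\alpha \geq 10A_j$ crosses every $\alpha$-arc of length $B_{j-1}$.
\end{Lem}

\begin{proof}
Suppose $p$ misses an $\alpha$-arc $\tau$ of length $B_{j-1}$, and let $\tau' \subset \tau$ have length $3B_j$. If $L$ is the length of either arc, then at most $L/3$ of its $L$ gaps meet $p$, and fewer than $L/3$ contain more than $3n/L$ edges. So $\tau$ and $\tau'$ have gaps $y$ and $y'$ that miss $p$ and contain at most $6A_{j-1}$ and $2A_j$ edges, respectively. The corresponding gap curves $e$, $e'$ miss $p$ and have levels $j-1$ and $j$. They fill $\Sigma$, so $p$ lies in an open disk component of $\Sigma \setminus (e \cup e')$.

The set $\alpha \setminus (e \cup e')$ consists of open arcs with endpoints in $\alpha \cap (y \cup y')$. There are at most $6A_{j-1} + 2A_j + 2$ of these arcs. Since $p$ is taut and lies in a disk, it crosses each of them at most once. Thus $|p|_\alpha < 10A_j$, a contradiction.
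\end{proof}

\begin{Lem}
\label{blocklem}
The word spelled by a $\beta$-arc $\sigma$ of length at least $A_2$ is blocking.
\end{Lem}

\begin{proof}
The edges of the Whitehead graph are the arcs of $\sigma$ in $P$. Suppose that removing a vertex $v$ disconnects the graph, and let $X$ be one of the resulting components. Take a regular neighborhood in $P$ of the circles in $X$ and all edges incident to them. Its frontier misses $\sigma$ and separates $X$ from some other circle different from $v$. So some component $\omega$ of the frontier is a wave based at $v$ or an essential loop in $P$. Removing bigons with $\beta$ makes $\omega$ taut and keeps it disjoint from $\sigma$. We have $|\omega|_\alpha = 0$, and $|\omega|_\beta \geq \gamma^+/2 \geq 10B_1$ by Lemma~\ref{wavelem}. By the mirror version of Lemma~\ref{denselem}, $\omega$ crosses every $\beta$-arc of length $A_2$, a contradiction.
\end{proof}

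\section{Grids and parallel paths}
\label{parallelsect}

A \textit{grid} is a finite set of $\alpha$-lines and $\beta$-lines, at least two of each, in which every $\alpha$-line meets every $\beta$-line. The four outermost lines bound a quadrilateral. Any line that enters it must cross to the opposite side, so every polygon inside it has four sides.

An Euler characteristic count shows that if the polygons of $\Sigma \setminus (\alpha \cup \beta)$ have $2k_1, 2k_2, \dots$ sides, then $\sum (k_i - 2) = 4g-4$. Call a polygon \textit{singular} if it has more than four sides. There is at least one singular polygon, and the singular polygons have fewer than $12g$ sides on $\alpha$ in total.

\begin{Lem}
\label{gridlem}
For $j \geq 2$, no grid has $11A_j$ $\alpha$-lines and $3B_{j-1}$ $\beta$-lines.
\end{Lem}

\begin{proof}
Suppose there is such a grid. Let $p$ run along its middle $\beta$-line, crossing all the $\alpha$-lines except the first and last. Let $\tau$ be an $\alpha$-arc of length $B_{j-1}$ that contains a corner of a singular polygon. By Lemma~\ref{denselem}, some lift of $\tau$ crosses $p$. This lift lies in the interior of the quadrilateral, where there are no singular polygons.
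\end{proof}

Call an edge of $\alpha$ \textit{$\ell$-regular} if, when we leave it on either side and move parallel to $\beta$, the first $\ell$ polygons that we meet are nonsingular. Each side of a singular polygon spoils at most $\ell$ edges, so at most $12g\ell$ edges fail to be $\ell$-regular. Deleting their interiors cuts $\alpha$ into at most $13g\ell$ pieces, which we call \textit{$\ell$-blocks}. The $\beta$-lines through a lift of an $\ell$-block all cross the same $\ell$ consecutive $\alpha$-lines on each side of it.

\begin{Def}
Two paths in $\tilde\Sigma$ are \textit{parallel} if they cross the same $\alpha$-lines in the same order. Two paths in $\Sigma$ or in $\hat\Sigma$ are \textit{parallel} if they have parallel lifts to $\tilde\Sigma$.
\end{Def}

Parallel paths spell the same word. The goal of this section is a converse for long paths that cross $\beta$ relatively few times.

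\begin{Lem}
\label{extractlem}
Let $j \geq 3$. A taut path $p$ with $|p|_\beta \leq B_j$ and $|p|_\alpha \geq 30A_j$ has a subpath parallel to a $\beta$-arc of length $A_{j-2}$.
\end{Lem}

\begin{proof}
Put $\ell = A_{j-2}$. Some $\ell$-block has at least $n/(13g\ell) - 1$ edges, and this is more than $4B_{j-1}$. Let $\tau$ be an $\alpha$-arc of length $B_{j-1}$ in the middle of this block. By Lemma~\ref{denselem}, the middle third of $p$ crosses $\tau$. Lift this crossing to the center of the grid determined by the block. The grid has more than $B_j$ $\beta$-lines on each side of the crossing, so the lift of $p$ cannot leave through a $\beta$-side. Since $p$ is taut and goes on to cross $\alpha$ at least $\ell$ more times, it crosses the next $\ell$ $\alpha$-lines of the grid in order.
\end{proof}

The next Lemma is about an arbitrary disk system, and it will be used for two different ones.

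\begin{Lem}
\label{striplem}
Let $\lambda$ be an embedded union of loops that is tight with respect to a disk system for $H^+$. Suppose two distinct lifts $p$, $q$ of components of $\lambda$ to $\hat\Sigma$ cross the same consecutive walls $W_1, \dots, W_k$, and that the word they spell there is blocking. Then $p$, $q$ and arcs of $W_1$ and $W_k$ bound a rectangle in $\hat\Sigma$ that contains no complete wall.
\end{Lem}

\begin{proof}
Let $\hat\lambda$ be the preimage of $\lambda$. The points of $p$ and $q$ cut each $W_i$ into two arcs. Among all $2k$ of these arcs, choose one whose interior meets $\hat\lambda$ in the smallest number $\mu$ of points. Say it is $x \subset W_i$.

Suppose $i < k$, and consider the copy of $P$ between $W_i$ and $W_{i+1}$. It is cut by $p$ and $q$ into two regions. Let $U$ be the one adjacent to $x$, and let $X$ be the set of boundary circles contained in $U$. We claim that $X$ is empty.

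Each step of $p$ from one of the walls $W_1, \dots, W_k$ to the next has a translate in this copy of $P$. These translates are arcs of $\hat\lambda$, and they form the Whitehead graph of our word. This graph is connected after removing $W_{i+1}$. So if $X$ is nonempty, some translate joins a circle of $X$ to a circle outside $X \cup \{W_{i+1}\}$. It cannot cross $p$ or $q$, so it ends in the interior of $x$. The same translate of the corresponding step of $q$ joins the same two circles, so it also ends in the interior of $x$. The subarc of $x$ between these two endpoints is a translate of one of our $2k$ arcs, and it contains fewer than $\mu$ points of $\hat\lambda$. This contradiction proves the claim.

Thus $U$ is a rectangle. Because $\lambda$ is tight, the side of $U$ on $W_{i+1}$ also contains exactly $\mu$ points of $\hat\lambda$ in its interior. We can therefore repeat the argument up to $W_k$, and in the other direction down to $W_1$.
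\end{proof}

\begin{Lem}
\label{parallellem}
Let $p$, $q$ be lifts to $\hat\Sigma$ of taut paths, each crossing $\beta$ at most $B_8$ times. If they cross the same sequence of at least $30A_8$ distinct walls of $\alpha$, then they are parallel.
\end{Lem}

\begin{proof}
By Lemma~\ref{extractlem} with $j = 8$, a subpath of $p$ is parallel to a lift of a $\beta$-arc of length $A_6$. Apply Lemma~\ref{extractlem} with $j = 5$ to the corresponding subpath of $q$. This gives $A_3$ consecutive walls along which each of $p$ and $q$ is parallel to a lift of a $\beta$-arc. By Lemmas~\ref{blocklem} and~\ref{striplem}, these two lifts are equal or bound a rectangle. So $p$ and $q$ have lifts $\tilde p$, $\tilde q$ to $\tilde\Sigma$ that cross the same $\alpha$-lines over these $A_3$ walls.

Extend this range of walls as far as possible, and suppose it is not the whole sequence. At one end of the range, $\tilde p$ and $\tilde q$ cross a common $\alpha$-line, and then go on to two different lifts of the next wall $W$. Let $x$ be the arc of the common line between them. A $\beta$-line that crosses $x$ must cross $\tilde p$, or $\tilde q$, or every $\alpha$-line in the range. By Lemma~\ref{gridlem} with $j = 2$, there are at most $2B_8 + 3B_1$ such lines.

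Now follow $\tilde p$ back from its lift of $W$ to $x$, run alongside $x$, and follow $\tilde q$ to its lift of $W$. This path projects to a wave for $\alpha$ that crosses $\beta$ at most $4B_8 + 3B_1$ times. That is less than $\gamma^+/2$, contradicting Lemma~\ref{wavelem}.
\end{proof}

\section{Singular disks}
\label{disksect}

The following statement plays the role of Greendlinger's Lemma in small cancellation theory.

\begin{Lem}
\label{disklem}
Let $w$ be a nontrivial, cyclically reduced word in the basis dual to $\alpha$. If $w$ is trivial in $\pi_1(M)$, then the cyclic word $w$ has a subword that is spelled by a $\beta$-arc of length $A_7$.
\end{Lem}

\begin{proof}
Put $A = A_{12}$ and $B = B_9$. By Lemma~\ref{gridlem} with $j = 11$, no grid has $A$ $\alpha$-lines and $B$ $\beta$-lines. Assume that $w$ has no subword of the stated kind. By Lemma~\ref{extractlem} with $j = 9$, no subword of $w$ is then spelled by a taut path $p$ with $|p|_\alpha = A$ and $|p|_\beta \leq B$.

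\smallskip
\textit{A minimal disk.} Let $\mathcal{D}^+ \subset H^+$ and $\mathcal{D}^- \subset H^-$ be disjoint unions of disks bounded by $\alpha$ and $\beta$, respectively. Represent $w$ by a loop in the interior of $H^+$ that crosses $\mathcal{D}^+$ once for each letter. Extend it to a map $f : E \to M$ of a disk, in general position with respect to $\Sigma$ and $\mathcal{D}^\pm$. Then $Y = f^{-1}(\Sigma)$ is a union of circles, which we also regard as closed curves in $\Sigma$. Choose $f$ to minimize
$$ \kappa(f) = \frac{|Y|_\alpha}{A} + \frac{|Y|_\beta}{B}, $$
then the number of circles in $Y$, and then the number of circles in the preimages of $\mathcal{D}^+$ and $\mathcal{D}^-$.

No circle of $Y$ is null-homotopic in $\Sigma$. Otherwise we could map the subdisk it bounds into $\Sigma$ and push it off. For the same reason, the preimages of $\mathcal{D}^\pm$ contain no circles. Every subarc of $Y$ is taut. Otherwise we could lower $\kappa$ by straightening a circle of $Y$, changing $f$ only in a collar of that circle.

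Call the arcs of $f^{-1}(\mathcal{D}^\pm)$ \textit{rungs}. Cutting $E$ along $Y$ and the rungs gives \textit{faces}, each mapped to $H^+$ or to $H^-$. A face $Q$ with $m$ rungs in its boundary, counted with multiplicity, also has $m$ \textit{sides}: the arcs of $Y \cup \partial E$ between these rungs. Define its curvature to be $\chi(Q) - m/2$. The curvatures add up to $\chi(E) = 1$. A disk with $m = 2$ will be called a \textit{rectangle}. A disk with $m \leq 1$ has positive curvature, at most one. Every other face has curvature at most $-m/6$, and we call the sides of these faces \textit{negative}. Let $s^\pm$ be the number of negative sides of faces mapped to $H^\pm$.

\smallskip
\textit{Positive faces.} An \textit{$\alpha$-run} is a subarc of $Y$ that crosses $\beta$ exactly $7B$ times and $\alpha$ at most $A$ times. A \textit{$\beta$-run} crosses $\alpha$ exactly $7A$ times and $\beta$ at most $B$ times. Let $r_\alpha$ be the largest size of a family of disjoint $\alpha$-runs, and define $r_\beta$ similarly.

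Consider a face of positive curvature mapped to $H^+$. It cannot meet $\partial E$, since $w$ is nontrivial and cyclically reduced. So its intersection with $Y$ is a wave for $\alpha$ or an essential closed curve in $P$. By Lemma~\ref{wavelem} this contains an $\alpha$-run. Similarly, a positive face mapped to $H^-$ has a $\beta$-run in its boundary. Therefore
\begin{equation}
\label{curveq}
1 \leq r_\alpha + r_\beta - \frac{s^+ + s^-}{6}.
\end{equation}

\smallskip
\textit{Bands.} Take $r_\alpha$ disjoint $\alpha$-runs. Inside each one choose seven disjoint arcs, each beginning and ending on $\beta$ and containing $B$ points of $\beta$. Let $\omega$ be one of these $7r_\alpha$ arcs. Its $B-1$ segments between consecutive points of $\beta$ are sides of faces mapped to $H^-$. None of these segments is a wave for $\beta$, because $|\omega|_\alpha \leq A < \gamma^-/2$. So either $\omega$ contains a negative side, or all these faces are rectangles.

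In the second case the rectangles form a band, with $\omega$ on one side and an arc $\omega' \subset Y$ on the other. The band is embedded. Indeed, since $E$ is orientable, a rung with both ends in $\omega$ would force a nested sequence of such rungs, ending in a face with only one rung. Different arcs $\omega$ give disjoint arcs $\omega'$, since the points of $\beta$ on $\omega'$ are the other ends of the rungs that leave $\omega$.

We claim that $|\omega'|_\alpha \geq 7A$, so that $\omega'$ contains a $\beta$-run. Suppose not. Lifting the band to the universal cover of $H^-$ gives lifts of $\omega$ and $\omega'$ that cross the same $B$ walls of $\beta$. Since $7A \leq A_{13}$ and $B \geq 30B_{13}$, the mirror version of Lemma~\ref{parallellem} applies. So $\omega$ and $\omega'$ have lifts to $\tilde\Sigma$ that cross the same $B$ $\beta$-lines. Let $x$ and $x'$ be the arcs that join these lifts along the first and last of those lines. An $\alpha$-line that crosses $x$ or $x'$ either crosses one of the two lifts, or crosses all $B$ of the $\beta$-lines. Fewer than $A$ lines do the latter, so
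$$ |x|_\alpha + |x'|_\alpha < |\omega|_\alpha + |\omega'|_\alpha + 2A. $$

Each end of the band is a rung, and it can be homotoped within its disk of $\mathcal{D}^-$ to the image of $x$ or $x'$. The boundary of the band then maps to a null-homotopic loop in $\Sigma$. Redefine $f$ so that it maps the band into $\Sigma$, and push a slightly longer band across into $H^+$. The effect on $Y$ is to delete $\omega$ and $\omega'$, and to insert copies of $x$ and $x'$ pushed off $\beta$. This removes $2B$ crossings with $\beta$ and increases $|Y|_\alpha$ by less than $2A$. So it lowers $\kappa$, and the claim is proved.

Thus each of the $7r_\alpha$ arcs accounts for its own negative side or its own $\beta$-run, and
$$ 7r_\alpha \leq s^- + r_\beta. $$
The same argument applies to $\beta$-runs and faces mapped to $H^+$, using $7B \leq B_8$ and $A \geq 30A_8$. The one new possibility is that the far side of a band lies in $\partial E$. In that case a subword of $w$ would be spelled by a taut path with $A$ crossings of $\alpha$ and at most $B$ crossings of $\beta$, which we have excluded. Hence
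$$ 7r_\beta \leq s^+ + r_\alpha. $$
Adding these gives $s^+ + s^- \geq 6(r_\alpha + r_\beta)$, which contradicts~\eqref{curveq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{freithm}]
Take $D > 202C_0$. By Lemmas~\ref{disklem} and~\ref{blocklem}, every nontrivial element of the kernel of $\pi_1(H^+) \to \pi_1(M)$ has a blocking cyclic word. By Whitehead's Lemma it lies in no proper free factor. The same argument applies to $H^-$.
\end{proof}

\section{The Proof of Theorem~\ref{mainthm}}
\label{proofsect}

Throughout this section we abbreviate $d(\Sigma)$ to $d$.

\begin{proof}[Proof of Lemma~\ref{keylem}]
Put $C_1 = 202C_0$ and $C = 2C_1 + 4\delta$, and assume $d \geq C$. Let $c \in Z \setminus \Delta^+$. By Dehn's Lemma, $c$ is nontrivial in $\pi_1(H^+)$. By Lemma~\ref{disklem}, its reduced cyclic word has a subword $u$ that is spelled by a $\beta$-arc $\sigma$ of length $A_7$. This word is blocking, so Lemma~\ref{tightlem} gives a disk system $\alpha'$ that defines the same basis as $\alpha$ and for which $c$ is tight. Let $\sigma'$ be the subarc of $c$ that spells $u$ with respect to $\alpha'$. We will close up corresponding subarcs of $\sigma$ and $\sigma'$ to simple loops.

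Put $\ell = A_6$. Number the letters of $u$, and hence the points of $\sigma \cap \alpha$ and of $\sigma' \cap \alpha'$, from $1$ to $A_7$. For $\ell < k \leq A_7 - \ell$, the \textit{window} at $k$ is the subword of length $2\ell+1$ centered at $k$, considered up to inversion. Every window is blocking by Lemma~\ref{blocklem}. Two points of $\sigma$ in the same $\ell$-block have the same window, and $A_7 - 2\ell > 13g\ell$. So there are indices $k < k'$ with the same window. Choose them with $k' - k$ minimal.

Lift $\sigma$ to $\hat\Sigma$. Some covering transformation $h$ takes the $2\ell+1$ walls centered at $k'$ to those centered at $k$. By Lemma~\ref{striplem}, the lift and its image under $h$ bound a rectangle along these walls. The middle wall crosses this rectangle in an arc, which projects to an arc $x \subset \alpha$ joining the $k$-th and $k'$-th points of $\sigma$. Every strand of $\beta$ that crosses $x$ runs the full length of the rectangle, so it has the same window. By the minimality of $k' - k$, the arc $x$ contains no point of $\sigma$ with index strictly between $k$ and $k'$. So $x$ and the subarc of $\sigma$ from $k$ to $k'$ form a simple loop $e$.

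The same argument applies to $c$ and $\alpha'$. It gives an arc $x' \subset \alpha'$ that closes up the subarc of $\sigma'$ from $k$ to $k'$ to a simple loop $e'$. Both $e$ and $e'$ represent the conjugacy class of $h^{-1}$, so they are freely homotopic in $H^+$.

The loop $e$ is a gap curve of a $\beta$-arc of length $L = k' - k + 1 \leq A_7$. The strands of $\beta$ through $x$ lift to a grid with more than $11A_5$ $\alpha$-lines, so $i(e,\beta) \leq 3B_4$ by Lemma~\ref{gridlem}. If $L$ were at most $A_3$, then $e$ would have both level $3$ and level $4$, which is impossible. So $L > A_3$, and Lemma~\ref{levellem}(4) gives
$$ d(e,\Delta^-) \leq C_1, \qquad d(e,\Delta^+) \geq d - C_1 > 3\delta. $$
By Lemma~\ref{rigidlem}, there is a $t \in G^+$ with $t(e') = e$.

Now $e'$ is a bicorn of $c$ and a component of $\alpha'$, and these are in minimal position because $c$ is tight. So $e$ lies within $\delta$ of a geodesic from $t(c)$ to a meridian $a \in \Delta^+$. Let $a_0$ be a point of $\Delta^+$ nearest to $t(c)$. Then $e$ is within $2\delta$ of $[t(c),a_0] \cup [a_0,a]$. The second segment stays within $\delta$ of $\Delta^+$, so $e$ is within $2\delta$ of the first. It follows that
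$$ d(t(c),e) \leq d(t(c),\Delta^+) - d(e,\Delta^+) + 4\delta. $$
Since $t$ preserves $\Delta^+$, we conclude that
$$ d(t(c),\Delta^-) \leq d(c,\Delta^+) - d + 2C_1 + 4\delta. $$
The statement with the signs exchanged follows by renaming the handlebodies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $D = 100C$ and $G = \langle G^+, G^- \rangle$. Since $G \subset \Gamma(M,\Sigma)$, every image of a meridian under $G$ lies in $Z$. Conversely, given a loop in $Z$, choose $c$ in its $G$-orbit as close as possible to $\Delta^+ \cup \Delta^-$. If $c$ were not a meridian, Lemma~\ref{keylem} would move it closer. This proves (1).

Lemma~\ref{keylem} also shows that every loop of $Z \setminus \Delta^\pm$ is at least $d - C$ from $\Delta^\pm$. So the connected components of $Z$ in the curve graph are the $G$-translates of $\Delta^+$ and $\Delta^-$, and distinct components are at least $d - C$ apart. They are permuted by $\Gamma(M,\Sigma)$.

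We claim that an element $\psi \in \Gamma(M,\Sigma)$ that preserves the pair $\{\Delta^+,\Delta^-\}$ is trivial. Such a class extends over $M$, and it has finite order because $d > 3$~\cite{meddist}. It is realized by a periodic homeomorphism of $\Sigma$. A periodic homeomorphism that extends over a handlebody extends periodically, so $\psi$ is the restriction of a periodic homeomorphism of $M$. This acts on $\pi_1(M)$ by an inner automorphism, because $\iota \circ \psi$ is homotopic to $\iota$ and $\iota_*$ is onto. By~\cite{hempel} and geometrization, $M$ is aspherical and $\pi_1(M)$ has trivial center. By Borel's theorem~\cite{conray}, a finite group acting effectively on such a manifold injects into $Out(\pi_1(M))$. This proves the claim.

Now suppose $\phi \in \Gamma(M,\Sigma)$ takes $\Delta^+$ to $\Delta^\epsilon$ for some sign $\epsilon$. Choose $c \in \phi(\Delta^-)$ at distance $d$ from $\Delta^\epsilon$. By Lemma~\ref{keylem}, some $t \in G^\epsilon$ moves $c$ to within $C$ of $\Delta^{-\epsilon}$. Since $C < d - C$, we have $t(c) \in \Delta^{-\epsilon}$. Thus $t\phi$ preserves the pair $\{\Delta^+,\Delta^-\}$, and by the claim it is trivial. So $\epsilon = +$ and $\phi \in G^+$. Every element of $\Gamma(M,\Sigma)$ can be brought to this form by composing with an element of $G$, so $\Gamma(M,\Sigma) = G$. We have also shown that the stabilizer of $\Delta^+$ is $G^+$, and that no element takes $\Delta^+$ to $\Delta^-$. By symmetry, the stabilizer of $\Delta^-$ is $G^-$.

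It remains to prove that the product is free. Let $\mathcal{T}$ be the graph whose vertices are the components of $Z$ and whose edges are the $G$-translates of the pair $\{\Delta^+,\Delta^-\}$. It is connected and bipartite. The group $G$ acts on it with quotient a single edge, with trivial edge stabilizers and with vertex stabilizers conjugate to $G^\pm$. By Bass--Serre theory it suffices to show that $\mathcal{T}$ has no cycle.

First, distinct neighbors $Y$, $Y'$ of a vertex of $\mathcal{T}$ satisfy
\begin{equation}
\label{fareq}
d(Y,Y') \geq 2d - 2C.
\end{equation}
To see this, take $y \in Y$ nearest to $Y'$. By Lemma~\ref{keylem}, some neighbor $X'$ of $Y'$ has $d(y,X') \leq d(Y,Y') - d + C$. Since $\mathcal{T}$ is bipartite, $X' \neq Y$, so $d(y,X') \geq d - C$.

Suppose $\mathcal{T}$ has a cycle. Fix a loop $c$ in one of its vertices, and let $X$ be a vertex of the cycle with $d(c,X)$ maximal. Then $d(c,X) \geq d - C$. Let $p \in X$ be nearest to $c$, and let $z$ be the point of a geodesic $[p,c]$ at distance $\lfloor d/3 \rfloor$ from $p$.

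Let $Y$ be either neighbor of $X$ on the cycle. Let $[q,y]$ be a geodesic of length $d$ from $X$ to $Y$, and let $y_0 \in Y$ be nearest to $c$. In the geodesic pentagon with corners $c, p, q, y, y_0$, the point $z$ is within $3\delta$ of one of the other four sides. This cannot be $[p,q]$, which stays within $\delta$ of $X$. If it is $[q,y]$, then $d(z,Y) \leq 2d/3 + 6\delta + 1$. If it is $[y,y_0]$, then $d(z,Y) \leq 4\delta$. If it is $[y_0,c]$, then $d(z,Y) \leq d/3 + 6\delta$, because $d(c,Y) \leq d(c,X)$. So both neighbors of $X$ on the cycle are within $2d/3 + 6\delta + 1$ of $z$. Since $d \geq 100C$, this contradicts~\eqref{fareq}. Thus $\mathcal{T}$ is a tree, and $G = G^+ * G^-$.
\end{proof}

\end{document}
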